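# Chromatic splitting in coheight one at every prime and height

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beaudry, Goerss and Henn proved at the prime 2 that the unit and $\zeta_2$ split off $L_{K(1)}L_{K(2)}S$ with a nonzero complement. We extend this to $L_{K(n-1)}L_{K(n)}S$ for every even $n$, and show that the unit does not split for any odd $n\ge3$. We also settle the remaining cases at odd primes. In particular, the weak chromatic splitting conjecture fails at infinitely many heights at every prime, and already at height 3 for $p=2,3$.

## 1. Introduction

Fix a prime $p$ and write $S_{K(n)}=L_{K(n)}S$. Hopkins' *weak chromatic splitting conjecture* at height $n$ predicts that $L_{n-1}S^\wedge_p\to L_{n-1}S_{K(n)}$ splits, meaning that it has a retraction as a map of spectra. This would imply that each unit map
$$\iota_{t,n}\colon S_{K(t)}\longrightarrow L_{K(t)}S_{K(n)},\qquad 1\le t<n,$$
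splits. The case $t=n-1$ is called *coheight one*.

### Previous results

* The conjecture holds for $n\le2$. The last case, $n=p=2$, is the main theorem of Beaudry–Goerss–Henn [BGH]. Its core is the equivalence
$$L_{K(1)}S_{K(2)}\simeq S_{K(1)}\vee\Sigma^{-1}S_{K(1)}\vee L_{K(1)}(\Sigma^{-2}S/2\vee\Sigma^{-3}S/2).$$
* Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou [BMR+, Corollary B] proved that $\iota_{n-1,n}$ splits if $p-1\nmid n-1$. This condition never holds at $p=2$. For $p-1\mid n-1$ they describe a potential obstruction.
* OpenAI [OAI] disproved the weak conjecture for $n=p\ge5$, and for $n=p+1$ with $p\ge7$.

To my knowledge, the splitting of $\iota_{n-1,n}$ was open at $p=2$ for every $n\ge3$, and no counterexample to the weak conjecture was known at $p=2$ or $3$.

### New results

**Theorem A.** Let $n\ge2$. The map $\iota_{n-1,n}$ splits if and only if either $p=2$ and $n$ is even, or $p$ is odd and $p-1\nmid n-1$.

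The splitting at odd primes is the result of [BMR+] above. Everything else follows from the next two theorems.

**Theorem B.** Let $p=2$ and let $n\ge2$ be even. The unit and the class $\zeta_n$ give a decomposition
$$L_{K(n-1)}S_{K(n)}\simeq S_{K(n-1)}\vee\Sigma^{-1}S_{K(n-1)}\vee X_n,\qquad X_n\ne0.$$

**Theorem C.** In each of the following cases $\iota_{t,n}$ does not split, so the weak chromatic splitting conjecture fails at height $n$.

1. $p=2$, $n\ge3$ is odd, and $t=n-1$.
2. $p$ is odd, $n\ge2$, $p-1\mid n-1$, and $t=n-1$.
3. $p$ is odd, $p-1\nmid n$, and either $p\le n<\sqrt3(p-1)$ or $n>3(p-1)$. Here $t$ is the largest multiple of $p-1$ below $n$.

Theorem B uses results of the preprint [BMR+], stated in §3. Theorem C is independent of that preprint. We do not identify $X_n$ for $n\ge4$, and we do not decide the full $L_{n-1}$-local conjecture at $p=2$ for even $n\ge4$.

### Methods and credit

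For Theorem B we show that a ring constructed in [BMR+] behaves at $p=2$ like cochains on $\mathbb{RP}^n$, and then use a Becker–Gottlieb transfer. A role for projective spaces is anticipated in the revised conjecture discussed in [BB, §5.6].

For Theorem C we compare descent exponents at two heights, an idea used in [OAI]. We add three ingredients:

* a duality argument that gains $t^2$ filtrations;
* a relative version that removes the central element $-1$ at $p=2$;
* nonvanishing of exponentially large powers of Euler classes.

The last ingredient is modelled on the gap theorem of [HHR] and the coordinates of [BHSZ]. Lemma 6.1(b) is suggested by Stolz's work on the level of projective spaces [Sto].

## 2. Conventions and standard facts

Let $E_h$ be the Lubin–Tate spectrum of the height $h$ Honda formal group over $\mathbb F_{p^h}$, and let $\mathbb G_h=\mathbb S_h\rtimes\mathrm{Gal}$ be its extended stabilizer group. Put
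$$E=E_t,\qquad B=L_{K(t)}S_{K(n)}.$$
Let $\mathfrak m\subset\pi_0E$ be the maximal ideal. Unless stated otherwise, modules, colimits and the smash product $\otimes$ are $K(t)$-local. Finite group actions are Borel actions.

We use the following facts about the $K(h)$-local category.

**(F1)** For closed $G\subset\mathbb G_h$, the map $E_h^{hG}\to E_h$ is descendable. If $U$ is open and normal in $G$, then $E_h^{hG}\to E_h^{hU}$ is a faithful $G/U$-Galois extension. It satisfies Galois descent for modules, and its trace pairing is perfect [DH, Ro, Ma].

**(F2)** Let $Z\triangleleft G$ be closed subgroups and let $X$ be an $E_h^{hG}$-module. The $E_h^{hZ}$-based Adams spectral sequence converges strongly and has the form
$$H^s_c\big(G/Z,\ \pi_*\mathrm{Hom}_{E_h^{hG}}(X,E_h^{hZ})\big)\Longrightarrow\pi_{*-s}\mathrm{Hom}_{E_h^{hG}}(X,E_h^{hG}).$$
The coefficients carry their natural profinite topology, defined by restriction to compact objects [D, Theorem 3.1].

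**(F3)** $\mathrm{Hom}(E_h,S_{K(h)})\simeq\Sigma^{-h^2}E_h$ as $E_h$-modules [Str].

**(F4)** Homotopy orbits and fixed points of finite groups agree. Hence homotopy fixed points commute with tensoring by any object [HSa].

We also use the theorems of Lazard and Serre [SW]. A compact $p$-adic Lie group of dimension $d$ without $p$-torsion has $p$-cohomological dimension $d$. If it is pro-$p$, it satisfies Poincaré duality.

For $p=2$, let $\chi\colon\mathbb G_n\to(\mathbb Z/4)^\times=\{\pm1\}$ be the determinant modulo 4, trivial on $\mathrm{Gal}$. Put
$$S'=E_n^{h\ker\chi},\qquad B'=L_{K(t)}S'.$$
For odd $p$, put $S'=S_{K(n)}$ and $B'=B$.

**Lemma 2.1.** For $p=2$, the map $B\to(B')^{h\{\pm1\}}$ is an equivalence.

*Proof.* The Galois extension $S_{K(n)}\to S'$ is descendable. So $S'$ lies in the thick subcategory generated by induced $\{\pm1\}$-spectra. On induced spectra, $L_{K(t)}$ commutes with homotopy fixed points. ∎

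## 3. Even heights at the prime 2

In this section $p=2$, $n$ is even, $t=n-1$ and $\mu=\{\pm1\}\subset\mathbb Z_2^\times$. Lubin–Tate spectra are taken over a finite field $k$ containing $\mathbb F_{2^n}$ and $\mathbb F_{2^t}$. Let $\kappa$ be the $E$-module $E/(2,u_1,\dots,u_{t-1})$. Inside $\mathbb S_n$ put
$$G^0=\ker(\det)\subset G^1=\det{}^{-1}(\mu).$$
Put $\mathbb G_{n,t}=\mathbb G_n\times_{\mathrm{Gal}}\mathbb G_t$, so that $\mathbb G_{n,t}/G^0\cong\mathbb G_t\times\mathbb Z_2^\times$.

We use the following results of [BMR+, Theorems D and E, §§1.2–1.3]. They are stated there without restriction on the prime.

**(B1)** There is a $K(t)$-local solid $\mathbb E_\infty$-ring $\widehat{\mathbb B}$ with a continuous $\mathbb G_{n,t}$-action, receiving equivariant ring maps from $E_n$ and $E$. It is the height $t$ Lubin–Tate theory of a perfectoid field $\widehat L$, the completed Gross–Torii extension of $k(\!(u_t)\!)$. Thus
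$$\pi_*(\kappa\otimes_E\widehat{\mathbb B})=\widehat L[u^{\pm1}],$$
where $u$ comes from $E$ and $\widehat L$ has its metric topology.

**(B2)** $H^s_c(G^0,\widehat L)$ is one-dimensional over $k$ for $s=0,n$, and is zero otherwise.

**(B3)** For $Y=\widehat{\mathbb B}^{hG^0}$, the cofiber of $E\to Y$ is an invertible solid $E$-module, lifting the degree $n$ group in (B2).

Fixed points are formed in solid spectra and then evaluated on a point. Set
$$P'=Y^{h\mathbb G_t},\qquad P=(P')^{h\mu}.$$
The ring $P$ is called $\mathbb A_n$ in [BMR+]. Let $\mathbb G_n^1$ be the kernel of $\mathbb G_n\to\mathbb Z_2^\times/\mu\cong\mathbb Z_2$. By (B1) there are ring maps
$$B'\to P',\qquad L_{K(t)}E_n^{h\mathbb G_n^1}\to P,$$
equivariant for $\mu$ and $\mathbb Z_2$ respectively.

**Lemma 3.1.** $E\otimes P\simeq\widehat{\mathbb B}^{hG^1}$.

*Proof.* By (F4) it suffices to show that $E\otimes P'\to Y$ is an equivalence. For torsion-free open normal subgroups $U\subset\mathbb G_t$, finite Galois descent gives $E^{hU}\otimes P'\simeq Y^{hU}$.

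Let $F$ be a finite complex of type $t$. By (B3), the groups $\pi_j(Y\otimes F)$ are finite and discrete. The spectral sequences
$$H^s_c(U,\pi_*(Y\otimes F))\Rightarrow\pi_*(Y^{hU}\otimes F)$$
vanish for $s>t^2$, and their colimit over $U$ is concentrated in $s=0$. Hence $\operatorname{colim}_U Y^{hU}\simeq Y$. Since $\operatorname{colim}_U E^{hU}\simeq E$, the lemma follows. ∎

**Lemma 3.2.** $H^*_c(G^1,\widehat L)\cong k[\chi]/(\chi^{n+1})$, with $|\chi|=1$.

*Proof.* We first show that $\chi$ is nilpotent in $H^*_c(G^1,\mathbb F_2)$. The only involution in a division algebra is $-1$, and $\det(-1)=1$ because $n$ is even. So the closed sets
$$\{g\in G^1:\ \chi(g)=-1,\ g^2\in N\},$$
indexed by the open normal subgroups $N$ of $G^1$ contained in $G^0$, have empty intersection. By compactness one of them is empty. For that $N$, the class $\chi$ vanishes on every elementary abelian 2-subgroup of $G^1/N$. It is therefore nilpotent, by Quillen's theorem [Q].

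By (B2), the Hochschild–Serre spectral sequence for $G^0\subset G^1$ has two rows. Each is free of rank one over $H^*(\mu,k)=k[\chi]$, since $\mu$ acts trivially on any line over $k$. Call the generators $1$ and $\varepsilon$. The only possible differential is determined by $d_{n+1}\varepsilon=c\chi^{n+1}$ with $c\in k$. Nilpotence of $\chi$ forces $c\ne0$. ∎

*Proof of Theorem B.* The two lemmas give a spectral sequence
$$k[\chi,u^{\pm1}]/(\chi^{n+1})\Longrightarrow\pi_*(\kappa\otimes P).\tag{3.1}$$
Thus $P$ has finite-dimensional Morava $K$-theory, so it is dualizable [HSt, Theorem 8.6].

For a perfect $E$-module $N$, the categorical dimension is
$$\operatorname{length}\pi_0(\kappa\otimes_EN)-\operatorname{length}\pi_1(\kappa\otimes_EN).$$
Indeed, both quantities are additive, and $N$ has a finite free resolution because $\pi_0E$ is regular local. By (3.1), the element $\dim P\in\pi_0S_{K(t)}$ maps to
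$$\sum_{s=0}^n(-1)^s=1\in\pi_0E.$$
Hence $\dim P$ is a unit.

Let $\mathbb Z\subset\mathbb Z_2$ act on $P$. The trace of the regular representation is a map $P\to S_{K(t)}$. It is $\mathbb Z$-equivariant, because $P$ is a dualizable algebra in spectra with $\mathbb Z$-action. The equivariant composite
$$S_{K(t)}\to L_{K(t)}E_n^{h\mathbb G_n^1}\to P\to S_{K(t)}$$
has underlying map $\dim P$, so it is an equivalence. Taking $\mathbb Z$-fixed points shows that
$$S_{K(t)}\vee\Sigma^{-1}S_{K(t)}\to B$$
splits. Its components are the unit and $\zeta_n$ [DH, §8].

It remains to show $X_n\ne0$. By Lemma 2.1 and (F4), the map $\kappa^{B\mu_+}\to\kappa\otimes P$ factors through $\kappa\otimes B$. In the spectral sequence for $\kappa^{B\mu_+}$, the classes $1$ and $\chi^2u^{-1}$ are permanent cycles; the second detects a complex Euler class. Their images in (3.1) are nonzero. They cannot be hit, since all differentials have length at least 3. Thus $\pi_0(\kappa\otimes B)$ has length at least 2, while the two spheres contribute length 1. ∎

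## 4. An obstruction to splitting

From now on we are in one of two situations:

* $p=2$ and $n$ is odd. Put $e=2$ and $Z=\{\pm1\}$.
* $p$ is odd and $p-1\nmid n$. Put $e=p-1$ and $Z=1$.

We regard $Z$ as a central subgroup of both $\mathbb G_n$ and $\mathbb G_t$. For $p=2$ we have $\mathbb G_n=Z\times\ker\chi$. So in both situations $Z$ acts on $B'$, with fixed points $B$.

Let $t=em<n$ with $m\ge1$. Let $\gamma$ be a primitive fourth root of unity if $p=2$, and a primitive $p$-th root otherwise. Let $\mathbb Q_{p^m}$ be the unramified extension of $\mathbb Q_p$ of degree $m$. The field $\mathbb Q_{p^m}(\gamma)$ has degree $t$, so it embeds in the height $t$ division algebra. This gives commuting subgroups of $\mathbb S_t$:
$$H=\langle\gamma\rangle\supset Z,\qquad C=\mu_l,\quad\text{where } l=p^m-1.$$

Put $\Gamma=H\times Z$, and let $\Delta\subset\Gamma$ be the diagonal copy of $Z$. Then $\Gamma/\Delta\cong H$. The group $\Gamma$ acts on $E$ through its first factor. It acts on $B'$ and on $\widetilde E=L_{K(t)}E_n$ through its second factor.

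For a real representation $V$ of $H$, let $a_V\in\pi_0(E\otimes S^V)^{hH}$ be its Euler class. For any representation $V$ of $\Gamma$, we say that $a_V$ has **weight $w$** if the corresponding map $E\otimes S^{-V}\to E$ is a composite of $w$ maps of $\Gamma$-equivariant $E$-modules, each null on restriction to $\Delta$. Weights add under products. Representations of $H$ are inflated to $\Gamma$ along the first projection.

**Proposition 4.1.** Let $V$ be a representation of $H$. Suppose that $a_V$ is nonzero in $\pi_0(E\otimes S^V)^{hH}$ and has weight $w$, with $t^2+w>n^2$. Then $\iota_{t,n}$ does not split.

To prove this, fix a torsion-free open normal pro-$p$ subgroup $U$ of $\mathbb G_t$ contained in $\mathbb S_t$. Put
$$R=E^{hU},\qquad T=E\otimes\widetilde E.$$
Let $\mathcal C$ be the category of $\Gamma$-equivariant $R\otimes B'$-modules. Call a map in $\mathcal C$ a *ghost* if it becomes null after base change to $T$ and restriction to $\Delta$.

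We show that $n^2+1$ ghosts compose to zero, and that a splitting would give a nonzero composite of $t^2+w$ ghosts.

**Lemma 4.2.** The unit $R\otimes\widetilde E\to\mathrm{Coind}_\Delta^\Gamma T$ has a $\Gamma$-equivariant $R\otimes\widetilde E$-linear retraction.

*Proof.* Let $I_t=(p,v_1,\dots,v_{t-1})$. By Landweber exactness, $T$ is even periodic, and $L=\pi_0T/I_t$ classifies isomorphisms between the Honda formal group and the formal group over $\pi_0\widetilde E/I_t$. The latter has height exactly $t$. By Lazard's theorem, $L$ is a pro-Galois extension of $\pi_0\widetilde E/I_t$ with group $\mathbb G_t$. The group $\Delta$ acts trivially on $L$, since isomorphisms of formal groups commute with $[-1]$.

Choose open normal subgroups $U=U_0\supset U_1\supset\cdots$ of $\mathbb G_t$ with trivial intersection. Put $T_i=E^{hU_i}\otimes\widetilde E$, so that $T=\operatorname{colim}T_i$. The $U_i$-cohomology of $L$ vanishes in positive degrees. Descent along $E^{hU_i}\to E$ therefore shows that $T_i$ is even, with $\pi_0T_i/I_t=L^{U_i}$. By completeness, an element of $\pi_0T_i$ that is a unit modulo $I_t$ is a unit.

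Galois theory gives $y_0\in\pi_0T_{i+1}$ whose trace under $U_iH/U_{i+1}$ is $1$ modulo $I_t$. Take its multiplicative norm
$$y_1=N_1^\Delta(y_0)\in\pi_0T_{i+1}^{h\Delta}.$$
Modulo $I_t$, this is $y_0$ for odd $p$ and $y_0^2$ for $p=2$. So it still has trace $1$. Put $y=\mathrm{tr}_\Delta^\Gamma(y_1)$. The map
$$T_{i+1}\to T_i,\qquad x\mapsto\mathrm{tr}_{U_i/U_{i+1}}(yx),$$
is $\Gamma$-equivariant and $T_i$-linear, and sends $1$ to a unit. Hence each $T_i\to T_{i+1}$ has an equivariant linear retraction. Composing these and using the Milnor sequence gives a retraction $T\to T_0$.

The same norm construction gives an element of $\pi_0T^{h\Delta}$ whose transfer to $\Gamma$ is a unit. Multiplication by this element, followed by transfer, splits $T\to\mathrm{Coind}_\Delta^\Gamma T$. ∎

**Lemma 4.3.** Any composite of $n^2+1$ ghosts is null.

*Proof.* The group $\mathbb S_n/Z$ has no $p$-torsion. For $p=2$ it is isomorphic to $\mathbb S_n\cap\ker\chi$, which does not contain $-1$. For odd $p$, an element of order $p$ would force $p-1\mid n$. So $\mathbb S_n/Z$ has cohomological dimension $n^2$.

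Apply (F2) to $Z\triangleleft\mathbb G_n$. The coefficients are semilinear $W(\mathbb F_{p^n})$-modules, so $\mathrm{Gal}$ contributes no higher cohomology. Thus the $E_2$-term vanishes for $s>n^2$, for every $X$. Let $I$ be the fiber of $S_{K(n)}\to E_n^{hZ}$. It follows that the map from the $K(n)$-local $(n^2+1)$-st tensor power of $I$ to $S_{K(n)}$ is null.

Base change to $S'$ in the $K(n)$-local category. This turns $I$ into the fiber of $S'\to E_n$, and gives a $Z$-equivariant $S'$-linear nullhomotopy. The map from the uncompleted tensor power over $S'$ factors through the completed one, so it is null as well. Applying $L_{K(t)}$, we find that
$$J^{\otimes_{B'}(n^2+1)}\to B',\qquad J=\mathrm{fib}(B'\to\widetilde E),$$
is null as a map of $Z$-equivariant $B'$-modules.

Let $f\colon X\to X'$ be a ghost. By adjunction and Lemma 4.2, the composite $X\to X'\to\widetilde E\otimes_{B'}X'$ is null in $\mathcal C$. So $f$ factors through $J\otimes_{B'}X'$. A composite of $n^2+1$ ghosts with target $X'$ therefore factors through the null map $J^{\otimes(n^2+1)}\otimes_{B'}X'\to X'$. ∎

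Let $D=\mathrm{Hom}_R(E,R)$, an $H$-equivariant $E$-module, and let $\delta\colon D\to R$ be evaluation at $1$. By (F1), $R\simeq\mathrm{Hom}(R,S_{K(t)})$ as $R$-modules. By (F3), the underlying $E$-module of $D$ is then $\Sigma^{-t^2}E$. Thus $D$ is an invertible equivariant $E$-module.

**Lemma 4.4.** The map $\delta\otimes B'$ is a composite of $t^2$ ghosts.

*Proof.* Put $G=UH$, $\bar R=E^{hG}$ and $A=E^{hZ}$. Galois descent identifies $H$-equivariant $R$-modules with $\bar R$-modules. It takes $\delta$ to a map $\bar\delta\colon\bar D\to\bar R$, where $\bar D$ is an $E^{hH}$-module. Apply (F2), with coefficient module
$$N=\pi_j\mathrm{Hom}_{\bar R}(\bar D,A)=\pi_j\mathrm{Hom}_A(\bar D\otimes_{\bar R}A,A).$$

For $U'\subset U$ open and normal in $G$, Galois theory gives
$$E^{hU'H}\otimes_{\bar R}A\simeq\prod_{G/U'H}A.$$
The resulting idempotents define a $U$-equivariant ring map from the locally constant integer-valued functions on $G/H\cong U$ to $\pi_0(E^{hH}\otimes_{\bar R}A)$. These functions act semilinearly on $N$. They act continuously, since they act through $A$-linear endomorphisms of $\bar D\otimes_{\bar R}A$.

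They therefore also act on the discrete Pontryagin dual $N^\vee$. The idempotents of the cosets of $U'$ show that $(N^\vee)^{U'}$ is an induced $U/U'$-module. Passing to the colimit gives $H^s_c(U,N^\vee)=0$ for $s>0$. The same argument applies after twisting by the orientation character of $U$.

By Poincaré duality, $H^s_c(U,N)=0$ for $s<t^2$. By the Hochschild–Serre spectral sequence, $H^s_c(G/Z,N)=0$ for $s<t^2$.

So $\bar\delta$ has $A$-Adams filtration at least $t^2$. It is thus a composite of $t^2$ maps, each null after base change to $A$. After further base change to $E$ these maps are $Z$-equivariantly null, because $Z$ acts on $E$ by $A$-algebra maps. Since $\Delta\subset Z\times Z$, the corresponding maps in $\mathcal C$ are ghosts. ∎

*Proof of Proposition 4.1.* Consider the map of $H$-equivariant $R$-modules
$$\varphi\colon D\otimes S^{-V}\xrightarrow{a_V}D\xrightarrow{\delta}R.$$
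Restriction from $E$-modules to $R$-modules has right adjoint $\mathrm{Hom}_R(E,-)$. The adjoint of $\varphi$ is the $E$-linear map $a_V\colon D\otimes S^{-V}\to D$. This is nonzero, since $D$ is invertible and $a_V\neq0$. Hence $\varphi\ne0$.

On the other hand, $\varphi\otimes B'$ is a composite of $w+t^2$ ghosts, so it is null by Lemma 4.3. By adjunction, (F4) and Lemma 2.1, the composite
$$D\otimes S^{-V}\xrightarrow{\varphi}R\longrightarrow(R\otimes B')^{hZ}\simeq R\otimes B$$
is null. A retraction of $\iota_{t,n}$, tensored with $R$, would give $\varphi=0$. ∎

## 5. Nonvanishing of Euler classes

For $p=2$, let $\sigma$ be the sign representation of $H=C_4$. For odd $p$, let $\lambda$ be a faithful complex character of $H=C_p$.

**Proposition 5.1.** The class $a_V\in\pi_0(E\otimes S^V)^{hH}$ is nonzero in the following cases.

1. $p=2$ and $V=2^{m+1}\sigma$.
2. $p$ is odd, $m\ge2$, and $V=\frac{p^m+1}{2}\lambda$.
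3. $p$ is odd, $m=1$, and $V=(p-1)^2\lambda$.

*Proof.* Case 3 follows from the Hopkins–Miller computation, which shows that $\beta_1^{(p-1)^2}\neq0$ in $\pi_*E_{p-1}^{hC_p}$; see [He, §5]. The class $\beta_1$ has filtration 2, so it vanishes on the 1-skeleton $S(\lambda)$ of $EC_p$. It is therefore divisible by $a_\lambda$.

For cases 1 and 2 we construct an equivariant quotient with sparse homotopy groups.

**Step 1: an invariant ideal.** Put $E'=E^{hC}$. Since $p\nmid l$, this is an $H$-equivariant retract of $E$, with $\pi_*E'=(\pi_*E)^C$. Choose a $p$-typical orientation $x$ of the even ring $E'$. It gives classes $v_j\in\pi_*E'$. Comparing $x$ with $\gamma x$ gives the usual classes $t_j\in\pi_*E'$.

Choose a unit $u\in\pi_{-2}E$ that is a $C$-eigenvector. Its character $\theta$ is faithful. The elements $u_j=v_ju^{p^j-1}$, for $0<j<t$, form a basis of $\mathfrak m/(p,\mathfrak m^2)$. The character of $u_j$ is $\theta^{p^j-1}$. It depends only on $j$ modulo $m$, and is trivial exactly when $m\mid j$.

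The element $\gamma-1$ has valuation $1/e=m/t$. So on the special fiber, $\gamma$ is a power series $x+cx^{p^m}+\cdots$ with $c\ne0$. Hence $t_j\equiv0$ modulo $\mathfrak m$ for $0<j<m$, and $t_m$ is a unit in $\pi_*E$. The right unit formula [Ra, §4.3] gives
$$\gamma v_j\equiv\sum_{i\le j}v_i\,t_{j-i}^{p^i}\pmod{\mathfrak m^2}\qquad(j<t).$$
Thus, for $m<j<t$, the element $(\gamma-1)u_j$ of $\mathfrak m/(p,\mathfrak m^2)$ is a nonzero multiple of $u_{j-m}$ plus a combination of the $u_i$ with $i<j-m$.

Put $x_i=v_{t-m+i}$ for $0<i<m$, and define
$$\mathfrak a=(\gamma^ax_i:\ 0<i<m,\ 0\le a<e)\subset\pi_*E.$$
After scaling by powers of $u$, these generators form a basis of the sum of the nontrivial $C$-eigenspaces of $\mathfrak m/(p,\mathfrak m^2)$. Together with $p,u_m,\dots,u_{(e-1)m}$ they form a regular system of parameters. In particular, they form a regular sequence on $\pi_*E$ and on its summand $\pi_*E'$. Moreover,
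$$(\pi_*E/\mathfrak a)^C=O[u^{\pm l}],\qquad O=W(\mathbb F_{p^t})[[u_m,\dots,u_{(e-1)m}]].\tag{5.1}$$
So every element of $\pi_*E'$ of degree not divisible by $2l$ lies in $\mathfrak a$. This also shows that $\mathfrak a$ is $H$-stable.

**Step 2: an equivariant quotient.** Suppose first that $p=2$, and let $\rho$ be the regular representation of $Z$. Regard Borel $Z$-spectra as cofree genuine spectra. By Hahn–Shi [HaS, Theorem 1.9], $E$ is *strongly even*: for all $j$, the Mackey functor $\underline\pi_{j\rho-1}E$ vanishes and restriction $\pi^Z_{j\rho}E\to\pi_{2j}E$ is bijective. The same holds for the retract $E'$. So $x_i$ lifts to $\bar x_i\in\pi^Z_{*\rho}E'$. For odd $p$, put $\bar x_i=x_i$.

Using tensor induction of $E'$-modules, set
$$M=\bigotimes_{0<i<m}N_Z^H(E'/\bar x_i),$$
with the tensor product over $E'$. There is an $H$-equivariant unit $E'\to M$. As a $Z$-spectrum, $M$ is the iterated cofiber of the classes $\gamma^a\bar x_i$ with $0\le a<|H/Z|$.

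Put $Q=H/Z$. It acts on $M^{hZ}$, and acts freely on the unit sphere $S(V)$. We will prove that
$$\pi_0M^{hZ}=O,\qquad H_s\big(S(V)/Q;\ \pi_{-s}M^{hZ}\big)=0\quad(s>0).\tag{5.2}$$

This suffices. If $a_V=0$, the unit of $M^{hH}$ lifts to
$$(M^{hZ}\otimes S(V)_+)^{hQ}\simeq(M^{hZ}\otimes S(V)_+)_{hQ}.$$
By (5.2), $\pi_0$ of this spectrum comes from a single free orbit. So $1\in O$ has the form $\sum_{q\in Q}qz$. This is impossible, since $Q$ has order $p$ and acts trivially on the residue field of $O$.

**Step 3: proof of (5.2) for odd $p$.** Let $M_0$ be the iterated cofiber of the listed generators of $\mathfrak a$ on $E'$. By (5.1), $\pi_*M_0=O[u^{\pm l}]$.

The spectrum $M$ is obtained from $M_0$ by also coning off the classes $\gamma^{p-1}x_i$. So it has a finite filtration with bottom layer $M_0$. The other layers are suspensions of $M_0$ by degrees congruent modulo $2l$ to
$$d_I=\sum_{i\in I}(2p^i-1),\qquad\emptyset\ne I\subset\{1,\dots,m-1\}.$$
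We have $5\le d_I\le p^m-4$, so these layers have no homotopy in degrees $-p^m,\dots,1$. Therefore $\pi_0M=O$, and $\pi_{-s}M=0$ for $0<s\le p^m=\dim S(V)$.

**Step 4: proof of (5.2) for $p=2$.** A strongly even $Z$-spectrum $X$ has only even slices, namely $\Sigma^{j\rho}H\underline{\pi_{2j}X}$ with constant coefficients [HM, §§2.4, 3.1]. Slices with $j\ge0$ have no negative homotopy groups. For $c>0$,
$$\pi^Z_{-s}\big(\Sigma^{-c\rho}H\underline N\big)=\widetilde H^{s-c-1}(\mathbb{RP}^{c-1};N),\tag{5.3}$$
which vanishes unless $c+2\le s\le2c$.

Applying this to the $\rho$-suspensions of $X$ gives $\pi^Z_{j\rho-2}X=0$ for all $j$. The long exact sequence then shows that the cofiber of a map $\Sigma^{j\rho}X\to X$ is strongly even, provided the map is injective on underlying homotopy. By induction $M$ is strongly even, with $\pi_*M=O[u^{\pm l}]$. In particular $\pi_0M^{hZ}=O$.

The slices of $M$ occur only for $j$ divisible by $l$. Put $N=\pi_{-2l}M$. By (5.3), for $0<s\le2l+1$ the slice spectral sequence gives
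$$\pi_{-s}M^{hZ}\cong\widetilde H^{s-l-1}(\mathbb{RP}^{l-1};N).$$
This isomorphism commutes with $\gamma$, by naturality. Since $l$ is odd and $N$ is torsion-free, each of these groups is $0$ or $N/2$. The group is $0$ for $s=2l+1=\dim S(V)$. For smaller $s$, the homology in (5.2) is group homology of $Q$. So it suffices to show that $N/2$ is an induced $Q$-module.

Work modulo $(2,\mathfrak a)$. By (5.1),
$$\gamma x=x+\tau x^{2^m}+\cdots,$$
where $\tau$ has degree $2l$ and is a unit by Step 1. Also $v_1,\dots,v_{m-1}$ vanish, so
$$\gamma^2x=[-1](x)=x+v_mx^{2^m}+\cdots.$$
Comparing the two formulas gives $\tau+\gamma\tau=v_m$.

Put $y=\gamma\tau/\tau$. Then $y-1$ is a uniformizer of $O/2=\mathbb F_{2^t}[[u_m]]$, and $\gamma y=y^{-1}\neq y$. So $O/2$ is a totally ramified quadratic extension of $(O/2)^Q$, with basis $1,y^{-1}$. Hence $N/2=(O/2)\tau^{-1}$ has basis $\tau^{-1},\gamma(\tau^{-1})$ over $(O/2)^Q$. It is therefore induced. ∎

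## 6. Weights, and the proof of Theorem C

Let $\lambda'$ be a faithful complex character of the cyclic group $\Gamma/\Delta$. For odd $p$, take $\lambda'=\lambda$.

**Lemma 6.1.**

(a) The class $a_{\lambda'}$ has weight 2.

(b) For $p=2$, the class $a_{4\sigma}$ has weight 6.

*Proof.* (a) The inclusion $S^0\to S^{\lambda'}$ factors through the equivariant 1-skeleton, which is a wedge of circles. Both resulting maps are nonequivariantly null, and $\Delta$ acts trivially on all three spaces. Now dualize and tensor with $E$.

(b) Put $A=E^{h\Delta}\simeq E^{hZ}$, with its action of $\Gamma/\Delta=\langle\gamma\rangle\cong C_4$. We first show that the Hopf class $\eta$ vanishes in the coinvariants of $\pi_1A$.

The cofiber sequence for the sign representation of $Z$ gives an exact sequence
$$\pi_2E\xrightarrow{\mathrm{tr}}\pi^Z_\rho E\longrightarrow\pi_1A\longrightarrow\pi_1E=0.$$
By strong evenness, $\pi_1A\cong\pi_2E/2$. The middle map is multiplication by the Euler class, so this identification is the $\gamma$-equivariant edge map
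$$\pi_1A\to H^1(Z,\pi_2E)=\pi_2E/2.$$
The class $\eta$ comes from $E^{hH}$. Its image is therefore $c(\gamma^2)=(1+\gamma)c(\gamma)$ for some crossed homomorphism $c\colon H\to\pi_2E$. Modulo 2, this vanishes in the coinvariants.

By (a), it suffices to show that $a_{4\sigma}$ is $\Gamma$-equivariantly divisible by $a_{\lambda'}^3$. Equivalently, we must show that the $C_4$-map
$$S(3\lambda')_+\to S^0\to S^{4\sigma}\to A\otimes S^{4\sigma}$$
is null.

Let $\Lambda=S(3\lambda')/C_4$, a 5-dimensional lens space. In the Atiyah–Hirzebruch spectral sequence for stable $C_4$-maps $S(3\lambda')_+\to S^{4\sigma}$, only $H^4(\Lambda;\mathbb Z)$ and $H^5(\Lambda;\pi_1S)$ contribute. The component of $a_{4\sigma}$ in $H^4(\Lambda;\mathbb Z)=\mathbb Z/4$ is the ordinary Euler class
$$e(4\sigma)=(2c_1(\lambda'))^2=0.$$
So the class comes from $H^5(\Lambda;\pi_1S)$, which is generated by $\eta$ on the top cell. Its image in $H^5(\Lambda;\pi_1A)=(\pi_1A)_{C_4}$ is zero, as shown above. Hence the composite is null. ∎

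*Proof of Theorem C.* By Propositions 4.1 and 5.1, it suffices to check that the weight $w$ given by Lemma 6.1 satisfies $w>n^2-t^2$.

*The prime 2.* Here $t=2m$ and $n=2m+1$. The class $a_{2^{m+1}\sigma}=(a_{4\sigma})^{2^{m-1}}$ has weight $3\cdot2^m$. For every $m\ge1$,
$$3\cdot2^m>4m+1=n^2-t^2.$$

*Odd primes.* Write $n=t+r$, with $t=m(p-1)$ and $1\le r\le p-2$.

* If $m=1$, then $w=2(p-1)^2$, and the condition is $n^2<3(p-1)^2$. This includes $n=p$ for every $p\ge3$.
* If $m=2$ and $r=1$, then $w=p^2+1>4p-3=n^2-t^2$.
* If $m\ge3$, then $w=p^m+1$, and
$$n^2-t^2\le(p-2)\big(2m(p-1)+p-2\big).$$
For $m=3$, $w$ exceeds this bound by $p^3-7p^2+22p-15>0$. Increasing $m$ by one raises $w$ by $p^m(p-1)$ and raises the bound by only $2(p-2)(p-1)$.

These cover all the cases of Theorem C. ∎

Theorem A follows from Theorem B, cases 1 and 2 of Theorem C, and [BMR+, Corollary B].
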